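# A Universal Plane Domain for $H^\infty$ and the Failure of Matrix Extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a circle domain $\Omega\subset\mathbb C$ such that, for every connected open subset $X$ of a Stein manifold, the Banach algebra $H^\infty(X)$ is a retract of $H^\infty(\Omega)$. Consequently, some left invertible matrices over $H^\infty(\Omega)$ have no invertible extension, the Bass stable rank of $H^\infty(\Omega)$ is infinite, and every compact connected polyhedron is a retract of its maximal ideal space.

## 1. Introduction.

For a complex manifold $X$, write $H^\infty(X)$ for the algebra of bounded holomorphic functions with the supremum norm, and $\mathcal M(H^\infty(X))$ for its maximal ideal space. The *extension problem* asks whether a left invertible $n\times k$ matrix over $H^\infty(X)$, $k<n$, forms the first $k$ columns of an invertible matrix over $H^\infty(X)$. By a theorem of Lin [Li], the only obstructions are topological ones on $\mathcal M(H^\infty(X))$.

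For the unit disk $\mathbb D$ this space is the closure of $\mathbb D$ (Carleson [C]) and has dimension two (Suárez [S]), and the algebra has Bass stable rank one (Treil [Tr]). The extension problem has a positive answer for Carathéodory hyperbolic Riemann surfaces of finite type (Tolokonnikov [To]). Brudnyi [Br1] proved the same for all their unbranched coverings, by reducing to vector bundles over a two-dimensional compact space. Later positive results cover a wide class of infinitely connected plane domains [Br2]; see also [Br3], [BS].

Surfaces of infinite genus can behave very differently. On Myrberg's two-sheeted disk, bounded holomorphic functions do not distinguish the sheets [My]. Cole's surface violates the corona theorem, see [G2]. Lárusson's surfaces have the same algebra $H^\infty$ as a ball in $\mathbb C^n$, see [La] and the introduction of [Br1]. That introduction records the hope that such higher-dimensional behaviour is impossible inside the Riemann sphere, and the corona theorems of Garnett and Jones [GJ] and of Moore [Mo] point in the same direction.

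Our main result shows that one plane domain exhibits all of this behaviour.

**Theorem 1.1.** *There is a domain $\Omega$, obtained from $\mathbb D$ by removing a sequence of pairwise disjoint closed disks converging to the point $1$, with the following property. Let $X$ be a connected open subset of a Stein manifold or of a separable complex Banach space. Then there are a holomorphic map $\Phi:\Omega\to X$ and a unital homomorphism $\rho:H^\infty(\Omega)\to H^\infty(X)$ such that*
$$\rho(h\circ\Phi)=h\quad\text{for all }h\in H^\infty(X).$$

For example, $X$ may be any open Riemann surface or any domain in $\mathbb C^n$. The theorem answers the extension problem for plane domains in the negative.

**Theorem 1.2.** *For all $n,k$ with $1\le k\le n-2$ there is a left invertible $n\times k$ matrix over $H^\infty(\Omega)$ which does not extend to an invertible $n\times n$ matrix over $H^\infty(\Omega)$. The Bass stable rank of $H^\infty(\Omega)$ is infinite.*

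The range of $k$ is sharp, since a left invertible $n\times(n-1)$ matrix extends over any commutative ring.

**Corollary 1.3.**

*(a) Every compact connected polyhedron is homeomorphic to a retract of $\mathcal M(H^\infty(\Omega))$. Hence this space is infinite-dimensional and has nonzero Čech cohomology in every degree.*

*(b) The closure of $\Omega$ in $\mathcal M(H^\infty(\Omega))$ contains analytic balls of every dimension.*

*(c) The dual of every separable complex Banach space is isometric to a $1$-complemented subspace of $H^\infty(\Omega)$.*

*(d) $\Omega$ is not dense in $\mathcal M(H^\infty(\Omega))$.*

The obstruction in Theorem 1.2 is different from the one in (d): for the matrices in that theorem, the Bezout equation for the minors is solvable.

The main step is Theorem 2.4, an approximate form of Myrberg's phenomenon in genus zero. Its proof combines a martingale estimate on a Cantor-type set, in the spirit of Garnett's example [Ga], with polynomials whose zeros crowd along a curve, as in MacLane's approximation theorem [Ma]. The assembly of finitely connected pieces into one domain follows an idea of Gamelin [G1] and Behrens [Be]. The column in Theorem 1.2 is a pullback of the universal unimodular column studied by Raynaud [Ra].

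## 2. Auxiliary Results.

Throughout, $|\cdot|$ is the maximum norm on $\mathbb C^M$, and $\mathcal O_M(U)$ is the set of holomorphic maps $g:U\to\mathbb C^M$ with $|g|\le1$. We write $\widehat{\mathbb C}$ for the Riemann sphere and put
$$\mathbb A:=\{1/2\le|z|\le2\},\qquad \|u\|_{\mathbb A}:=\max_{\mathbb A}|u|.$$

**2.1.** We first construct rational functions with prescribed behaviour on many disks and with a small sum of absolute values of residues.

**Lemma 2.1.** *Let $d\in\mathbb N$ and $\eta>0$. In $\{|z|<1/4\}$ there are finitely many disjoint disks*
$$\Delta_v=\{|\zeta_v|\le2\},\qquad \zeta_v:=(z-c_v)/r_v,$$
*and a finite set $\mathcal Z$ disjoint from them, together with weights $w_v>0$, $\sum_v w_v=1$, with the following property. For every $0\le j\le d$ and all unimodular numbers $\epsilon_v$ there is $\kappa(z)=\sum_{a\in\mathcal Z}\mu_a/(z-a)$ such that*
$$\sum_a|\mu_a|\le\eta,\qquad |r_v\kappa-\epsilon_vw_v\zeta_v^{\,j}|\le\eta w_v\ \text{ on each }\Delta_v.\tag{2.1}$$

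**Proof.** Take integers $T\ge1$, $b>d+1$ and a small $\delta>0$. For each word $v=(\omega_1,\dots,\omega_t)$ of $b$-th roots of unity, $0\le t\le T$, put $c_v:=\sum_{i\le t}\delta^i\omega_i$. Let $\mathcal Z$ consist of the points $c_v$ with $t=T$; we identify them with their words. The disks are indexed by the words with $t<T$, and
$$r_v:=\delta^{t+1}/4,\qquad w_v:=b^{-t}/T.$$
For small $\delta$, the disks and the points of $\mathcal Z$ are pairwise disjoint and lie in $\{|z|<1/4\}$.

Given $j$ and $(\epsilon_v)$, define
$$s_v:=\sum_{i=1}^t\epsilon_{(\omega_1,\dots,\omega_{i-1})}\,\omega_i^{j+1},\qquad \mu_a:=-4^{j+1}T^{-1}b^{-T}s_a .$$
For the uniform probability on $\mathcal Z$, the summands of $s_a$ are martingale differences of modulus one. By orthogonality,
$$\sum_a|\mu_a|\le4^{d+1}T^{-1/2}.$$
Moreover, the sum of $\mu_a$ over the words $a$ beginning with $(v,\omega)$ equals $-4^{j+1}w_vb^{-1}(s_v+\epsilon_v\omega^{j+1})$.

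On $\Delta_v$ put $u:=\zeta_v/4$, so that $|u|\le1/2$. Let $\delta\to0$ with $T,b$ fixed. The words not beginning with $v$ contribute $O(\delta)$ to $r_v\kappa$. Hence, uniformly in $u$ and $(\epsilon_v)$,
$$r_v\kappa\ \longrightarrow\ \frac{4^jw_v}{b}\sum_{\omega^b=1}\frac{s_v+\epsilon_v\omega^{j+1}}{\omega-u}=4^jw_v\,\frac{s_vu^{b-1}+\epsilon_vu^j}{1-u^b}.$$
Since $|s_v|\le T$, the limit differs from $\epsilon_vw_v\zeta_v^{\,j}$ by at most $4^{d+2}T2^{-b}w_v$. We obtain (2.1) by choosing first $T$, then $b$, and then $\delta$. $\Box$

**2.2.** Next we surround the central part of each $\Delta_v$ by a chain of zeros of a polynomial.

**Lemma 2.2.** *For the disks of Lemma 2.1 there is a polynomial $P$ such that*

- *$|P|<1$ on each disk $\{|\zeta_v|\le3/4\}$, and $|P|>1$ outside $\bigcup_v\{|\zeta_v|<3/2\}$;*
- *$P'\ne0$ on $\{|P|=1\}$, and each curve $\{|P|=1\}\cap\Delta_v$ has length less than $7$ in the coordinate $\zeta_v$.*

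**Proof.** We follow the usual proof of Hilbert's lemniscate theorem. Let $K:=\bigcup_v\{|\zeta_v|\le1\}$, and let $\mathcal G$ be the Green function of its complement with pole at infinity, set equal to $0$ on $K$. It is smooth up to the boundary circles from outside, with nonzero gradient there. Fix $t>0$ so small that $\{0<\mathcal G\le2t\}$ contains no critical points and lies in $\bigcup_v\{|\zeta_v|<3/2\}$, and each curve $\{\mathcal G=t\}\cap\Delta_v$ has length less than $7$ in $\zeta_v$.

Let $F_k$ be a Fekete polynomial of $K$ of degree $k$, normalized by $\max_K|F_k|=1$. Then $k^{-1}\log|F_k|\le\mathcal G$, and $k^{-1}\log|F_k|-\mathcal G\to0$ locally uniformly on $\widehat{\mathbb C}\setminus K$, see [R, §5.5]. These differences are harmonic, so their derivatives also tend to zero. Thus $P:=e^{-kt}F_k$ works for large $k$. $\Box$

**Lemma 2.3.** *Let $P,Z$ be polynomials. Suppose that $Z\ne0$ on $\mathbb A$, and that $\gamma:=\{|P|=1\}\cap\mathbb A$ lies in the interior of $\mathbb A$ and contains no zero of $P'$. Let holomorphic functions $h_k$ converge uniformly near $\mathbb A$ to $h$, where $|h|>4$ on $\mathbb A$. Put $q_k:=h_k+ZP^{W_k}$, with integers $W_k\to\infty$.*

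*Then, for large $k$, the set $\{|q_k|\le2\}\cap\mathbb A$ lies in the interior of $\mathbb A$ and has smooth boundary $\Sigma_k$. For every continuous $\varphi\ge0$ on $\mathbb A$,*
$$\limsup_{k\to\infty}\int_{\Sigma_k}\varphi\,|dz|\le4\int_\gamma\frac{\varphi}{|h|}\,|dz|.$$

**Proof.** Write $W=W_k$. Where $|q_k|\le2$, the quantity $|P|^W=|q_k-h_k|/|Z|$ lies between two positive constants. So this set is within distance $O(1/W)$ of $\gamma$, and on it
$$q_k'=W\,\frac{P'}{P}\,(q_k-h_k)+O(1).\tag{2.2}$$
This proves the first assertion.

Divide $\gamma$ into finitely many short arcs, near each of which $u=\log P$ is a coordinate. For $|\lambda|=2$, the equation $q_k=\lambda$ becomes
$$u-\frac1W\log\frac{\lambda-h_k}{Z}\ \in\ \frac{2\pi i}{W}\,\mathbb Z .$$
The left side is $O(1/W)$-close to the identity in $C^1$, uniformly in $\lambda$. Hence, apart from boundedly many points at the ends of the arcs, the solutions correspond bijectively to the points of $\gamma$ where $P^W=1$, and lie within $O(1/W)$ of them. Consecutive such points are $(2\pi+o(1))/(W|P'|)$ apart. By (2.2) we obtain Riemann sums:
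$$\sum_{z\in\mathbb A,\ q_k(z)=\lambda}\frac{\varphi(z)}{|q_k'(z)|}\ \longrightarrow\ \frac1{2\pi}\int_\gamma\frac{\varphi\,|dz|}{|\lambda-h|},$$
uniformly in $\lambda$. It remains to integrate over $|\lambda|=2$ with respect to arc length and use $|\lambda-h|\ge|h|/2$. $\Box$

**2.3.** Fix $m,M\in\mathbb N$, $R\ge4$ and $\varepsilon>0$.

A *marked polynomial* is a polynomial $q$ with $|q|>R$ on $\mathbb A$, together with finitely many pairwise disjoint $m$-tuples $(a_1,\dots,a_m)$ of distinct zeros in $\{|z|<1/2\}$. For each zero $a$ in these tuples we require a holomorphic branch $\psi_a$ of $q^{-1}$, defined near $\{|w|\le R\}$, with $\psi_a(0)=a$. The sets $\psi_a(\{|w|\le R\})$ are then pairwise disjoint and lie in $\{|z|<1/2\}$.

Put
$$\mathcal B(q):=\mathcal O_M(\{|z|<3/4,\ |q|>1\}).$$
For $g\in\mathcal B(q)$ and a marked zero $a$, define
$$g_a(\zeta):=g(\psi_a(1/\zeta)),\qquad 1/R<|\zeta|<1.$$
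Thus $g_a$ is the restriction of $g$ to one sheet of the map $1/q$. We say that $g$ *matches* the tuple $(a_1,\dots,a_m)$ if $|g_{a_i}-g_{a_1}|<\varepsilon$ on $\{|\zeta|=1/2\}$ for all $i$.

**Theorem 2.4.** *There is a marked polynomial $q$ such that every $g\in\mathcal B(q)$ matches at least one of its tuples.*

**Proof.** Choose $N\ge1$ with $2^{1-N}<\varepsilon/2$ and put $C_0:=2^{N+5}$. For a marked polynomial $q$, let $\mathcal K(q)$ be the span of the functions $1/(z-a)$, where $a$ runs over all zeros of $q$ in $\{|z|<1/2\}$. Write
$$J_l(q,g;u):=\oint_{|z|=1/2}g\,q^l\,u\,dz.$$
Let $\mathcal B_n(q)$ consist of those $g\in\mathcal B(q)$ for which
$$|J_l(q,g;\kappa)|\le C_0\|\kappa\|_{\mathbb A}\quad\text{for all }\kappa\in\mathcal K(q),\ 0\le l\le n.\tag{2.3}$$
We prove the following statement by downward induction on $n=N,\dots,0$.

$(*_n)$ *There is a marked polynomial $q$ such that every $g\in\mathcal B_n(q)$ matches one of its tuples.*

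Since $\mathcal B_0(q)=\mathcal B(q)$, statement $(*_0)$ is the theorem.

*Step 1. Proof of $(*_N)$.* Choose $\tau\in(0,1/4)$ with $12C_0\tau<\varepsilon/4$, and distinct points $a_1,\dots,a_m$ of modulus at most $\tau$. For large $\Lambda$, the polynomial $q:=\Lambda\prod_i(z-a_i)$ is marked by the single tuple $(a_1,\dots,a_m)$.

The branches $\psi_{a_i}$ map $\{|w|<c\Lambda\}$ into $\{|z|<1/2\}$, with $c>0$ independent of $\Lambda$. So for $g\in\mathcal B(q)$ the coefficients of $g_{a_i}(\zeta)=\sum_{l\in\mathbb Z}\beta_{i,l}\zeta^l$ satisfy
$$|\beta_{i,l}|\le1,\qquad |\beta_{i,-l}|\le(c\Lambda)^{-l}\qquad(l\ge0).$$

Take $\kappa:=(z-a_i)^{-1}-(z-a_1)^{-1}$, for which $\|\kappa\|_{\mathbb A}\le32\tau$. On $|w|=2$, the pullback of $\kappa\,dz$ by $\psi_a$ is $(w^{-1}\operatorname{res}_a\kappa+O(1/\Lambda))\,dw$. Moving the contour to $\{|q|=2\}$ gives, uniformly in $g$,
$$\frac1{2\pi i}J_l(q,g;\kappa)=\beta_{i,l}-\beta_{1,l}+O(1/\Lambda),\qquad 0\le l\le N.$$
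If $g\in\mathcal B_N(q)$, then $|\beta_{i,l}-\beta_{1,l}|\le6C_0\tau+O(1/\Lambda)$ for these $l$. Therefore, on $|\zeta|=1/2$,
$$|g_{a_i}-g_{a_1}|\le12C_0\tau+2^{1-N}+O(1/\Lambda).$$
This is less than $\varepsilon$ for large $\Lambda$.

*Step 2. The new polynomials.* Let $q$ satisfy $(*_{n+1})$, where $n<N$. Below, $C$ denotes constants depending only on $q,M,N$.

Apply Lemma 2.1 with $d:=\deg q$ and a small $\eta$, to be fixed in terms of $q,M,N$. Take $P$ from Lemma 2.2 and put $Z(z):=\prod_{a\in\mathcal Z}(z-a)$. By Runge's theorem there are polynomials $p_k$ with $Zp_k\to q\circ\zeta_v$ uniformly near each $\Delta_v$. Choose integers $W_k\ge k+\max_{|z|\le3}|p_k|$ and set
$$q_k:=Z\,(p_k+P^{W_k}).$$

Then $q_k\to q\circ\zeta_v$ uniformly on $\{|\zeta_v|\le3/4\}$. Also $p_k/P^{W_k}\to0$ locally uniformly on $\{|z|<3,\ |P|>1\}$, so $|q_k|>R$ on $\mathbb A$ for large $k$. By Rouché's theorem, each tuple of $q$ gives a tuple of zeros of $q_k$ in each $\Delta_v$. In the coordinate $\zeta_v$, the associated inverse branches converge to those of $q$. We mark $q_k$ by all these tuples.

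We claim that some $q_k$ satisfies $(*_n)$. Suppose, on the contrary, that for each large $k$ some $g^k\in\mathcal B_n(q_k)$ matches no tuple. Passing to a subsequence, we may assume that for every $v$ the maps $g^k$, written in the coordinate $\zeta_v$, converge locally uniformly to some $g^v\in\mathcal B(q)$.

For $l\le n$ and $u$ holomorphic near $\{|\zeta_v|\le2\}$, put
$$I^k_{v,l}(u):=\oint_{\partial\Delta_v}g^k\,q_k^l\,u\,d\zeta_v .$$
Apply Cauchy's theorem on $\{1/2\le|\zeta_v|\le2,\ |q_k|\ge2\}$. On the curves $\{|q_k|=2\}$ the integrand has norm at most $2^N|u|$. Lemmas 2.2 and 2.3 therefore give
$$\limsup_{k\to\infty}\big|I^k_{v,l}(u)-J_l(q,g^v;u)\big|\le28\cdot2^N\,\|u/q\|_{\mathbb A}.\tag{2.4}$$
The factor $1/q$ on the right is what will raise the exponent in (2.3) by one. Estimate (2.4) also implies
$$\limsup_{k\to\infty}|I^k_{v,l}(u)|\le C\max_{\Delta_v}|u|.\tag{2.5}$$
Along a further subsequence, $I^k_{v,l}(u)$ converges to a limit $I_{v,l}(u)$ for all $v$, all $l\le n$ and all polynomials $u$ of degree at most $d$.

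*Step 3. The limits are small for some $v$.* Fix $l\le n$, $j\le d$ and one of the $M$ coordinates. Choose unimodular $\epsilon_v$ so that this coordinate of $\epsilon_vI_{v,l}(\zeta_v^{\,j})$ is nonnegative, and take $\kappa$ as in (2.1). Then $\kappa\in\mathcal K(q_k)$ and $\|\kappa\|_{\mathbb A}\le4\eta$, so
$$|J_l(q_k,g^k;\kappa)|\le4C_0\eta.\tag{2.6}$$

For $a\in\mathcal Z$, let $\sigma_{a,k}$ be the circle about $a$ of radius $2/|q_k'(a)|$. Since $|P(a)|>1$, this radius is exponentially small in $W_k$. Hence $(P(z)/P(a))^{W_k}\to1$ and $|q_k|\to2$ uniformly on $\sigma_{a,k}$.

Consider the region bounded by these circles, the circles $\partial\Delta_v$, and $\{|z|=1/2\}$. For large $k$, the polynomial $q_k$ has no zeros there and $|q_k|>1$ on the boundary. So $|q_k|>1$ on the whole closed region, and Cauchy's theorem gives
$$J_l(q_k,g^k;\kappa)=\sum_vI^k_{v,l}(r_v\kappa)+\sum_{a\in\mathcal Z}\oint_{\sigma_{a,k}}g^kq_k^l\,\kappa\,dz.$$
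The upper limit of the norm of the last sum is at most $2^N\cdot2\pi\sum_a|\mu_a|\le C\eta$. By (2.1) and (2.5), replacing $r_v\kappa$ with $\epsilon_vw_v\zeta_v^{\,j}$ changes the first sum by at most $C\eta$ in the limit. Together with (2.6), this yields
$$\Big|\sum_vw_v\epsilon_vI_{v,l}(\zeta_v^{\,j})\Big|\le C\eta .$$

By the choice of $\epsilon_v$, summation over the coordinates and over $l,j$ gives
$$\sum_vw_v\sum_{l\le n}\sum_{j\le d}|I_{v,l}(\zeta_v^{\,j})|\le C\eta.$$
As $\sum_vw_v=1$, there is a single $v$ with
$$|I_{v,l}(\zeta_v^{\,j})|\le C\eta\quad\text{for all }l\le n,\ j\le d.\tag{2.7}$$

*Step 4. Conclusion.* Fix this $v$ and let $\kappa\in\mathcal K(q)$. Then $u:=q\kappa$ is a polynomial of degree less than $d$, with coefficients bounded by $C\|\kappa\|_{\mathbb A}$. By (2.4) and (2.7), for $l\le n$,
$$|J_{l+1}(q,g^v;\kappa)|=|J_l(q,g^v;u)|\le(C\eta+28\cdot2^N)\,\|\kappa\|_{\mathbb A}.$$
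The constant $C$ does not depend on $\eta$, so we may assume that $\eta$ was chosen with $C\eta\le1$. Then $g^v\in\mathcal B_{n+1}(q)$, and so $g^v$ matches a tuple of $q$.

Matching is a strict inequality on a compact set. Hence, for large $k$ in the subsequence, $g^k$ matches the corresponding tuple of $q_k$ in $\Delta_v$. This contradiction proves $(*_n)$. $\Box$

**2.4.** Let $Y$ be a connected complex manifold and $F\subset Y$ a finite set. We call a holomorphic map $\phi:U\to Y$ an *$(F,M,\varepsilon)$-model* if for every $g\in\mathcal O_M(U)$ there are $G\in\mathcal O_M(Y)$ and points $z_x\in\phi^{-1}(x)$ such that
$$|g(z_x)-G(x)|<\varepsilon\quad\text{for all }x\in F.$$
The points $z_x$ may depend on $g$.

**Proposition 2.5.** *Let $S$ be a connected open Riemann surface, $s_0\in S$, and let $F\subset S\setminus\{s_0\}$ be finite. For all $M$ and $\varepsilon$ there are a domain $D\subset\widehat{\mathbb C}$ bounded by finitely many disjoint circles, a point $o\in D$ with a compact neighbourhood $O\subset D$, and a holomorphic map $\phi:D\to S$ with $\phi(o)=s_0$, such that $\phi|_{D\setminus O}$ is an $(F,M,\varepsilon)$-model.*

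**Proof.** Let $\widetilde S$ be the universal covering of $S$. List its deck transformations as $\gamma_1,\gamma_2,\dots$, allowing repetitions. Each covering $S_i:=\widetilde S/\langle\gamma_i\rangle$ of $S$ is open and has cyclic fundamental group, so we may regard it as a domain in a sphere $\widehat{\mathbb C}_i$.

Choose a coordinate disk $\{|\zeta|<2\}$ centred at $s_0$. Fix one lift of it to $\widetilde S$, and use $\zeta$ also as a coordinate on the image of this lift in each $S_i$. Exhaust $S_i$ by smoothly bounded domains $U_{i,1}\Subset U_{i,2}\Subset\cdots$ containing $\{|\zeta|\le1\}$.

For $m\in\mathbb N$, take $q$ from Theorem 2.4 with the parameters $m$, $M$, $R=m+3$ and tolerance $1/m$. For each marked zero $a$, occupying the $i$-th place of its tuple, remove $\psi_a(\{|w|\le1\})$ from $\widehat{\mathbb C}$. In its place attach a copy of $\widehat{\mathbb C}_i\setminus\{|\zeta|\le1/R\}$, identifying $\zeta$ with $\psi_a(1/\zeta)$ for $1/R<|\zeta|<1$. The resulting Riemann surface is a connected sum of spheres, hence a sphere.

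Inside this sphere, let $D_m$ be the union of $\{|q|>1\}\cup\{\infty\}$ and the copies of
$$U_{i,m}':=U_{i,m}\setminus\{|\zeta|\le1/R\}.$$
It is connected, and its complement consists of finitely many nondegenerate continua. By Koebe's theorem, $D_m$ is biholomorphic to a domain bounded by finitely many disjoint circles.

Define $\phi:D_m\to S$ by $\zeta\circ\phi=1/q$ on $\{|q|>1\}\cup\{\infty\}$, and as the covering projection on each copy of $U'_{i,m}$. These definitions agree on the overlaps. Put $o:=\infty$ and $O:=\{|z|\ge r\}\cup\{\infty\}$, with $r$ large.

Suppose that $\phi|_{D_m\setminus O}$ is not a model for any $m$, and let $g^m$ witness the failure. By Theorem 2.4, $g^m$ matches some tuple. Restricting $g^m$ to the pieces attached at that tuple gives maps $g^m_i\in\mathcal O_M(U'_{i,m})$, $i\le m$, with
$$|g_i^m-g_1^m|<1/m\quad\text{on }|\zeta|=1/2.$$
Along a subsequence, $g^m_i$ converges for each $i$ locally uniformly on $S_i\setminus\{\zeta=0\}$. The limit is bounded, so it extends to $G_i\in\mathcal O_M(S_i)$.

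The pullbacks of the $G_i$ to $\widetilde S$ agree on a circle, hence everywhere. Their common value is invariant under every $\gamma_i$, so it descends to $G\in\mathcal O_M(S)$. Each $x\in F$ has a preimage in $S_1$ which belongs to $U'_{1,m}$ for large $m$, and there $g^m_1\to G(x)$. This contradicts the choice of $g^m$. $\Box$

**2.5.** We now pass to higher dimensions by smoothing a grid of complex lines. Call a point of $\mathbb C^n$ *dyadic* if the real and imaginary parts of its coordinates are dyadic rationals.

**Lemma 2.6.** *Let $Y\subset\mathbb C^n$ be a bounded domain containing $0$, and let $F\subset Y$ be a finite set of dyadic points. For all $M$ and $\varepsilon$ there are a connected open Riemann surface $S$, a holomorphic map $\psi:S\to Y$, and points $s_x\in\psi^{-1}(x)$, $x\in F\cup\{0\}$, with the following property. For every $g\in\mathcal O_M(S)$ there is $G\in\mathcal O_M(Y)$ such that $|g(s_x)-G(x)|<\varepsilon$ for all $x\in F$.*

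**Proof.** Let $L_k:=\{\lambda\in2^{-k}\mathbb Z[i]:|\lambda|\le k\}$, and call the points of $L_k^n$ grid points. For each grid point $x\in Y$ and each $j\le n$, choose a closed disk $\Delta_{x,j}$ centred at $x$ and parallel to the $j$-th axis. We take its radius between $\frac13\operatorname{dist}(x,\partial Y)$ and $\frac12\operatorname{dist}(x,\partial Y)$, with no grid points on its boundary.

Let $\Gamma_k$ be the smallest set that contains $0$ and, together with each $x$, all grid points of the disks $\Delta_{x,j}$. Since $Y$ is connected, for large $k$ this set contains all grid points of any given compact subset of $Y$. Call $u:\Gamma_k\to\mathbb C^M$ *admissible* if, at the grid points of each $\Delta_{x,j}$ with $x\in\Gamma_k$, it agrees with an element of $\mathcal O_M(\operatorname{int}\Delta_{x,j})$.

For large $k$, every admissible $u$ is within $\varepsilon/2$ on $F$ of some $G\in\mathcal O_M(Y)$. Indeed, consider admissible maps $u_k$ with $k\to\infty$. By the Schwarz lemma, applied one coordinate at a time, they are locally uniformly Lipschitz. So a subsequence converges at all dyadic points of $Y$ to the restriction of a continuous map $G$. By Montel's theorem, $G$ is holomorphic on coordinate disks through dyadic points, and by continuity on all coordinate disks in $Y$. Thus $G\in\mathcal O_M(Y)$, which proves the assertion.

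Fix such a $k$ and put $p(w):=\prod_{\lambda\in L_k}(w-\lambda)$. For small $\tau>0$ consider
$$C_\tau:=\Big\{(t,z)\in\widehat{\mathbb C}\times Y:\ p(z_j)=\frac{\tau}{t-j},\ \ 1\le j\le n\Big\}.$$
The critical values of $p$ are nonzero. So $p'(z_j)=0$ at a point of $C_\tau$ forces $t-j=O(\tau)$, which can hold for at most one $j$. As the right sides are Möbius functions of $t$, the equations have rank $n$. Thus $C_\tau$ is a smooth curve. It contains $s_x:=(\infty,x)$ for each grid point $x\in Y$.

Parametrize $\Delta=\Delta_{x,j}$ by $w=z_j$. We lift it to $C_\tau$ by setting $t:=j+\tau/p(w)$ and, for $i\ne j$, taking for $z_i$ the solution near $x_i$ of
$$p(z_i)=\frac{\tau}{j-i}\Big(1-\frac{\tau}{\tau+(j-i)p(w)}\Big).\tag{2.8}$$
In $\Delta$ the right sides of (2.8) have $n-1$ poles near each grid point, at distances of order $\tau$ from it and from each other. Remove the disks of radius $\tau^{3/2}$ about these poles. On the rest of $\Delta$ the right sides are $O(\tau^{1/2})$. Hence the lift is a well defined holomorphic map $\sigma_\tau$ from this connected perforated disk into $C_\tau$, and it sends each grid point $y$ to $s_y$.

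It follows that all $s_x$, $x\in\Gamma_k$, lie in one component $S_\tau$ of $C_\tau$. The projection $\psi:S_\tau\to Y$ is nonconstant, so $S_\tau$ is an open surface.

Suppose that the conclusion fails for $g_\tau\in\mathcal O_M(S_\tau)$ along a sequence $\tau\to0$. We may assume that $u(x):=\lim g_\tau(s_x)$ exists on $\Gamma_k$. We may also assume that, inside each $\Delta_{x,j}$ with $x\in\Gamma_k$, the maps $g_\tau\circ\sigma_\tau$ converge locally uniformly off the grid points. The limit extends to some $U\in\mathcal O_M(\operatorname{int}\Delta_{x,j})$.

At a grid point $y$ of this disk, Cauchy's formula expresses $g_\tau(s_y)$ as an integral over a fixed small circle about $y$, plus integrals over $n-1$ removed circles. The latter are $O(\tau^{1/2})$, so $u(y)=U(y)$. Thus $u$ is admissible, which contradicts the choice of $k$ and $g_\tau$. $\Box$

Apply Lemma 2.6, and then Proposition 2.5 to $S$, $s_0$ and $\{s_x:x\in F\}$, both with tolerance $\varepsilon/2$. Composing the two maps gives the following.

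**Corollary 2.7.** *Proposition 2.5 remains true with $(S,s_0)$ replaced by $(Y,0)$, where $Y\subset\mathbb C^n$ is a bounded domain containing $0$ and $F\subset Y$ is a finite set of nonzero dyadic points.* $\Box$

## 3. Proofs of the Main Results.

**3.1. Proof of Theorem 1.1.**

*The domain.* Consider all triples $(Y,F,M)$ in which $Y\ni0$ is a connected finite union of polydisks in some $\mathbb C^n$ with dyadic centres and radii, $F\subset Y$ is a finite set of nonzero dyadic points, and $M\in\mathbb N$. Arrange them in a sequence in which each triple occurs infinitely often.

For the $k$-th triple, let $D_k,o_k,O_k,\phi_k$ be given by Corollary 2.7 with $\varepsilon=1/M$. Shrinking $O_k$ preserves the model property. So we may assume that $O_k$ is a closed round disk of the sphere on which $|\phi_k|<2^{-k}$.

Choose open disks $B_k\Subset\mathbb D$ with disjoint closures, converging to $1$. After a Möbius transformation we may assume that $O_k=\widehat{\mathbb C}\setminus B_k$ and $o_k=1$. Then $E_k:=\widehat{\mathbb C}\setminus D_k$ is a finite union of disjoint closed disks in $B_k$. Define
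$$\Omega:=\mathbb D\setminus\bigcup_kE_k .$$
Each $\phi_k$ is holomorphic on $\Omega$ and near $1$, and
$$\phi_k(1)=0,\qquad |\phi_k|<2^{-k}\ \text{ outside }B_k.\tag{3.1}$$
Its restriction to $\Omega\cap B_k$ is an $(F,M,1/M)$-model for the $k$-th triple.

*The map $\Phi$.* First let $X$ be a connected open subset of a separable Banach space $E\neq\{0\}$. We may assume that $0\in X$. Choose a finite or infinite linearly independent sequence $(e_i)$ with dense span $E_0$ and $\sum\|e_i\|\le1$. Identify $\mathbb C^n$ with the span of $e_1,\dots,e_n$, so that $\|x\|\le|x|$.

Any two points of $X\cap E_0$ can be joined by a polygon in $X\cap E_0$. Hence there are triples $(Y_j,F_j,j)$, $j\in\mathbb N$, of the above kind such that:

- $\overline{Y_j}\subset X$;
- every compact subset of any $X\cap\mathbb C^n$ lies in $Y_j$ for all large $j$;
- every nonzero dyadic point of $X\cap E_0$ lies in $F_j$ for all large $j$.

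Choose $\delta_j\in(0,1/j)$ so that the $\delta_j$-neighbourhood of $Y_j$ in $E$ lies in $X$. By (3.1) we can choose inductively $k_1<k_2<\cdots$ so that the $k_j$-th triple is $(Y_j,F_j,j)$ and
$$2^{1-k_j}<\delta_j,\qquad \sum_{i<j}|\phi_{k_i}|<\delta_j/2\ \text{ on }B_{k_j}.$$
The series $\Phi:=\sum_j\phi_{k_j}$ converges locally uniformly on $\Omega$, and
$$\|\Phi-\phi_{k_j}\|<\delta_j\quad\text{on }\Omega\cap B_{k_j}.\tag{3.2}$$
Outside the disks $B_{k_j}$ we have $\|\Phi\|<\delta_1$. Thus $\Phi$ maps $\Omega$ holomorphically into $X$.

*The homomorphism $\rho$.* Let $\alpha\subset H^\infty(\Omega)\setminus\{0\}$ be a finite set with $j\ge1$ elements. Apply the model property of $\phi_{k_j}$ to $(g/\|g\|_\infty)_{g\in\alpha}$. This gives points $z_{\alpha,x}\in\Omega\cap B_{k_j}$, $x\in F_j$, and holomorphic functions $G_{\alpha,g}$ on $Y_j$, $g\in\alpha$, bounded by $\|g\|_\infty$. In view of (3.2), they satisfy
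$$\|\Phi(z_{\alpha,x})-x\|<1/j,\qquad |g(z_{\alpha,x})-G_{\alpha,g}(x)|<\|g\|_\infty/j.\tag{3.3}$$

Take an ultrafilter on the set of all $\alpha$ which contains each set $\{\alpha:\alpha\supset\alpha_0\}$. Along it, $j\to\infty$. Put $\rho(0):=0$, and for $g\ne0$ define
$$\rho(g):=\lim_\alpha G_{\alpha,g}\quad\text{on }X\cap E_0.$$
By Montel's theorem, $\rho(g)$ is holomorphic on each $X\cap\mathbb C^n$ and bounded by $\|g\|_\infty$. If $x,y\in E_0$, the ball of radius $r$ about $x$ lies in $X$, and $\|y-x\|<r$, then the Schwarz lemma gives
$$|\rho(g)(x)-\rho(g)(y)|\le2\|g\|_\infty\|x-y\|/r.$$
So $\rho(g)$ extends continuously to $X$. On each complex line the extension is locally a uniform limit of holomorphic functions. Hence $\rho(g)\in H^\infty(X)$.

By (3.3), at every nonzero dyadic point $x\in X\cap E_0$,
$$\rho(g)(x)=\lim_\alpha g(z_{\alpha,x}),\qquad \lim_\alpha\Phi(z_{\alpha,x})=x.\tag{3.4}$$
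These points are dense in $X$. Therefore $\rho$ is a unital homomorphism and $\rho(h\circ\Phi)=h$ for all $h\in H^\infty(X)$.

Finally, let $X$ be a connected open subset of a Stein manifold $V$. Embed $V$ as a closed submanifold of some $\mathbb C^n$. By the Docquier–Grauert theorem, there is a holomorphic retraction $r$ of a neighbourhood of $V$ onto $V$, see [F]. Let $X'$ be the component of $r^{-1}(X)$ containing $X$, and let $\Phi',\rho'$ be constructed for $X'$. Then $\Phi:=r\circ\Phi'$ and $\rho(g):=\rho'(g)|_X$ have the required properties. $\Box$

**3.2. Proof of Theorem 1.2.** Put $p:=n-k+1\ge3$. The quadric
$$V:=\Big\{(a,b)\in\mathbb C^p\times\mathbb C^p:\ \sum_ia_ib_i=1\Big\}$$
is a Stein manifold containing the sphere $S^{2p-1}=\{(a,\bar a):\sum|a_i|^2=1\}$. Apply Theorem 1.1 to a bounded connected neighbourhood $X$ of this sphere in $V$. The column $f:=a\circ\Phi$ has entries in $H^\infty(\Omega)$, and the row $b\circ\Phi$ is a left inverse of it.

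Suppose that $f$ is the first column of an invertible matrix over $H^\infty(\Omega)$. Applying $\rho$ entrywise gives an invertible matrix over $H^\infty(X)$ with first column $a$. Restrict it to the sphere and apply the Gram–Schmidt process. We obtain a continuous section of the first column map $U(p)\to S^{2p-1}$.

By Bott's theorem [Bo], the image of $\pi_{2p-1}(U(p))$ in $\pi_{2p-1}(S^{2p-1})=\mathbb Z$ is $(p-1)!\,\mathbb Z$. So no section exists for $p\ge3$, and $f$ has no invertible extension.

The $n\times k$ matrix
$$\begin{pmatrix}I_{k-1}&0\\0&f\end{pmatrix}$$
is left invertible. Any invertible extension of it is block upper triangular, and its lower right $p\times p$ block would be an invertible extension of $f$. This proves the first assertion.

In a commutative ring of Bass stable rank at most $s$, every left invertible column of length greater than $s$ can be reduced to $(1,0,\dots,0)^T$ by elementary operations, and so has an invertible extension. Since $p\ge3$ is arbitrary, the stable rank of $H^\infty(\Omega)$ is infinite. $\Box$

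**3.3. Proof of Corollary 1.3.** For a bounded domain $X\subset\mathbb C^n$, define the continuous map
$$\iota:X\to\mathcal M(H^\infty(\Omega)),\qquad \iota(x)(g):=\rho(g)(x).$$
Let $\widehat\Phi:\mathcal M(H^\infty(\Omega))\to\mathbb C^n$ consist of the Gelfand transforms of the coordinates of $\Phi$. Then $\widehat\Phi\circ\iota=\mathrm{id}_X$, and the image of $\widehat\Phi$ lies in the polynomial hull of $\overline X$.

(a) Embed the polyhedron $K$ in $\mathbb R^n\subset\mathbb C^n$, and choose a continuous retraction $r$ of a neighbourhood of $K$ onto $K$. Since $K$ is polynomially convex, it has a bounded connected neighbourhood $X$ such that the polynomial hull of $\overline X$ lies in the domain of $r$. Then $r\circ\widehat\Phi$ is a continuous left inverse of $\iota|_K$.

(b) Take a ball for $X$. The map $\iota$ is an embedding, and its composition with the Gelfand transform of any $g$ is the holomorphic function $\rho(g)$. By (3.4), its image lies in the closure of $\Omega$.

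(c) Let $X$ be the open unit ball of a separable Banach space $E$. The map $\ell\mapsto\ell\circ\Phi$ from $E^*$ to $H^\infty(\Omega)$ and the map $g\mapsto d(\rho(g))(0)$ in the opposite direction are linear contractions. Their composition is the identity of $E^*$.

(d) Take $X=\{1<|z_1|^2+|z_2|^2<2\}$ and write $\Phi=(f_1,f_2)$, so that $|f_1|^2+|f_2|^2>1$ on $\Omega$. If $\Omega$ were dense in the maximal ideal space, then $f_1g_1+f_2g_2=1$ for some $g_1,g_2\in H^\infty(\Omega)$. Hence $z_1\rho(g_1)+z_2\rho(g_2)=1$ on $X$. By Hartogs' theorem this identity extends to the origin, which is impossible. $\Box$
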